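\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\AC}{\textup{AC}^0}
\newcommand{\val}{\operatorname{val}}
\newcommand{\lp}{\operatorname{lp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathsf F}
\newcommand{\Gap}{\textup{\textsc{Gap}}}
\newcommand{\Cut}{\textup{\textsc{Max-Cut}}}
\newcommand{\CSP}{\textup{\textsc{Max-CSP}}}
\newcommand{\PMM}{\textup{\textsc{Pmm}}}

\begin{document}

\title{The approximability of constraint satisfaction problems in $\AC^0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every maximum constraint satisfaction problem, the best
approximation ratio of circuits of polynomial size and constant depth. It is
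the integrality ratio of the basic linear programming relaxation. In
particular, $\AC^0$-circuits cannot distinguish bipartite graphs of bounded
degree from graphs in which no cut contains more than a $1/2+\varepsilon$
fraction of the edges. Nor can they distinguish satisfiable unique games from
games of value $\varepsilon$. The lower bounds are unconditional. To obtain
them, we show that labels on the edges of a random lift of a graph of large
girth fool $\AC^0$ as soon as they are independent and uniform on every forest.
\end{abstract}

\section{Introduction}

The problem \Cut\ asks for a partition of the vertices of a graph into two
parts that separates as many edges as possible. A random partition separates
half of the edges in expectation. Goemans and Williamson~\cite{GW} achieve the
ratio $0.878$ in polynomial time. Can the trivial ratio $1/2$ be improved in
$\AC^0$, that is, by circuits of polynomial size, constant depth and unbounded
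fan-in? These circuits capture constant time on a CRCW PRAM with polynomially
many processors~\cite{SV}.

The same question arises for every finite set $\Gamma$ of predicates. Write
$\val(I)$ for the largest fraction of the constraints of an instance $I$ that
can be satisfied simultaneously. For $0<s<c\le1$ we have the following promise
problem.
\begin{center}
\fbox{\begin{tabular}{rl}
\multicolumn{2}{l}{$\Gap_\Gamma(c,s)$}\\
\textit{Instance:}& An instance $I$ of $\CSP(\Gamma)$ with $\val(I)\ge c$ or $\val(I)\le s$.\\
\textit{Question:}& Is $\val(I)\ge c$?
\end{tabular}}
\end{center}
In several models of computation the tractable pairs $(c,s)$ are described by a
single relaxation. For polynomial time this is a semidefinite program, by
Raghavendra's reduction from unique games~\cite{Rag}. The weaker \emph{basic
linear program} plays this role for algorithms with constantly many queries
(Yoshida~\cite{Yos}) and for multi-pass streaming algorithms (Fei, Minzer and
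Wang~\cite{FMW}). Lower bounds in the last two models do not apply to $\AC^0$,
since a circuit may inspect all pairs, triples, and so on, of constraints at
once. Atserias and Dawar~\cite{AD} proved inapproximability results for
fixed-point logic with counting. These rely on a symmetry that circuits need
not have.

For $\AC^0$, the exact computation of a maximum cut is ruled out by the lower
bound for parity~\cite{FSS,Has86}. Some constant gaps follow from Braverman's
theorem~\cite{Bra} that polylogarithmic independence fools $\AC^0$. It implies
that satisfiable systems of linear equations on an expander look like random
systems, and the gadgets of~\cite{TSSW,Has01} then exclude ratios above $16/17$
for \Cut. We know of no earlier $\AC^0$ lower bound for estimating the maximum
cut within a ratio below that of Goemans and Williamson, and of none for
$c=1$ and a constant $s<1$. The latter problem has constant-depth circuits of
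quasipolynomial size (Proposition~\ref{prop:cut}). So no $\AC^0$-reduction from
parity to it exists, and Braverman's theorem, which also holds for
quasipolynomial size, cannot show it to be hard.

\paragraph{Our work.}
We show that the basic linear program describes the power of $\AC^0$ for
every~$\Gamma$. Let $\lp(I)$ be its optimum, and put
\[
\vartheta_\Gamma(c):=\inf\{\val(I)\mid \lp(I)\ge c\},\qquad
\rho_\Gamma:=\inf_I\frac{\val(I)}{\lp(I)} .
\]
Our main result (Theorem~\ref{thm:main}) says that for $s>\vartheta_\Gamma(c)$,
circuits of depth $d$ for $\Gap_\Gamma(c,s)$ need size $N^{(\log N)^\gamma}$,
where $\gamma>0$ depends only on $d$. This includes $c=1$, and it holds for
instances of bounded degree. Conversely, if $s<\vartheta_\Gamma(c)$ and $c<1$,
then the problem is in uniform $\AC^0$ (Theorem~\ref{thm:upper}). The optimal
approximation ratio in $\AC^0$ is $\rho_\Gamma$ (Corollary~\ref{cor:ratio}). For
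\Cut, for clauses of length two and for unique games, nothing better than a
random assignment is possible.

The upper bound adapts known ideas on solving such programs in parallel or
locally~\cite{Tre,Yos}. The hard instances are also of a familiar kind: as
in~\cite{Yos,FMW}, we blow up an instance with an integrality gap at random,
with or without a planted solution. The new part is the proof that circuits
cannot see the planted solution. Instances on the two sides of the gap differ
in a constant fraction of their constraints, so it does not suffice to show
that a circuit overlooks a small change of its input.

We encode the planted solution in labels on the edges of a random graph of
large girth. On every forest these labels are independent and uniform. We first
show that a circuit is fooled by the labels if every intermediate state of its
evaluation has almost all its Fourier weight on sets that meet each long path
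sparsely. We then establish this concentration by a reduction: a circuit that
violates it could be used to multiply many permutations in constant depth,
contrary to a theorem of Beame, Impagliazzo and Pitassi~\cite{BIP}. A recent
paper of Datta~\cite{Dat} also proves lower bounds for labelled random covers.
There the two distributions differ in a single label.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\Sym(n)$ for the group of permutations of
$[n]$. Logarithms are to base~$2$ unless indicated otherwise.

\paragraph{Constraint satisfaction.}
Fix a finite alphabet $\Sigma$ with $|\Sigma|\ge2$, an arity $r\ge2$, and a
nonempty set $\Gamma$ of satisfiable predicates $P:\Sigma^r\to\{0,1\}$. An
\emph{instance} $I$ of $\CSP(\Gamma)$ consists of a set of variables and a
nonempty list of constraints $C=(P,v_1,\dots,v_r)$, where $P\in\Gamma$ and the
variables $v_j$ are distinct. Repetitions in the list are allowed. The
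\emph{value} of an assignment is the fraction of the constraints it satisfies.
A random assignment shows that $\val(I)\ge|\Sigma|^{-r}$. The \emph{incidence
graph} $G(I)$ has a vertex for each variable and each entry of the list. It has
an edge $(C,v)$ whenever $v$ occurs in $C$.

A solution of the \emph{basic linear program} consists of a distribution $x_v$
on $\Sigma$ for each variable, and a distribution $\mu_C$ on $\Sigma^r$ with
marginals $x_{v_1},\dots,x_{v_r}$ for each constraint $C=(P,v_1,\dots,v_r)$.
The objective is the average of $\E_{\mu_C}P$ over the constraints. Its maximum
is $\lp(I)$. Clearly $\lp(I)\ge\val(I)$.

An instance of \emph{size} $N$ has its variables in $[N]$ and is given as a
table with $N$ rows. Each row is blank or contains one constraint, written in
binary.

\paragraph{Lifts.}
Let $B$ be a simple graph with a fixed orientation of its edges. Paths and
cycles ignore the orientation. For $\pi\in\Sym(n)^{E(B)}$ the \emph{$n$-lift}
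$B^\pi$ has the vertex set $V(B)\times[n]$. For every edge $e=(u,v)$ of $B$ and
every $i\in[n]$ it has an edge from $(u,i)$ to $(v,\pi_e(i))$. We call this edge
$(e,i)$, so that the set of edge names does not depend on $\pi$. Lifting
preserves degrees and does not decrease the girth. A \emph{random} lift~\cite{AL}
is one with uniformly distributed $\pi$.

For an instance $I$ and $\pi\in\Sym(n)^{E(G(I))}$, the instance $I^\pi$ has the
variables $(v,i)$ with $i\in[n]$. For each $C=(P,v_1,\dots,v_r)$ and $i\in[n]$
it has the constraint
\[
(C,i):=\big(P,(v_1,\pi_{C,v_1}(i)),\dots,(v_r,\pi_{C,v_r}(i))\big).
\]
Thus $G(I^\pi)=G(I)^\pi$.

\paragraph{Circuits.}
Our circuits have $\wedge$- and $\vee$-gates of unbounded fan-in, and any wire
may be negated. There is at most one wire between two gates. The \emph{size} is
the number of gates, including inputs and constants. The \emph{depth} is the
largest number of $\wedge$- and $\vee$-gates on a path. \emph{Uniform} means
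dlogtime-uniform. All lower bounds are for nonuniform circuits. We use three
known results.

\begin{theo}[Ajtai~\cite{Ajt}]\label{thm:count}
For every $\varepsilon>0$, uniform $\AC^0$-circuits can compute the number of
ones in a string up to a factor $1\pm\varepsilon$.
\end{theo}

Suppose that each cell of a table is blank or holds one of a fixed finite set
of real vectors. By applying Theorem~\ref{thm:count} to each of these vectors,
we can \emph{estimate the average} of the nonblank cells in uniform $\AC^0$.
The error is any prescribed positive constant, and the estimate lies in a fixed
finite set.

A \emph{$p$-random restriction} leaves each variable free with probability $p$
and otherwise fixes it to a uniform bit, independently for all variables.

\begin{theo}[H\aa stad~\cite{Has86}]\label{thm:switch}
Under a $p$-random restriction, a DNF or CNF of width at most $k$ has a decision
tree of depth at most $k$, except with probability at most $(10pk)^k$.
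\end{theo}

Applying this layer by layer, we see that under a $p^d$-random restriction a
circuit of depth $d$ and size $S$ has a decision tree of depth at most $k$,
except with probability at most $S(10pk)^k$.

In the promise problem $\PMM_{m,k}$ we are given
$\sigma_1,\dots,\sigma_k\in\Sym(m)$ as permutation matrices, and must decide
whether $\sigma_k\circ\dots\circ\sigma_1$ fixes $1$.

\begin{theo}[Beame, Impagliazzo and Pitassi~\cite{BIP}; see also
{\cite[Section~1.5]{Ros24}}]\label{thm:bip}
For every $d$ there is a $\beta>0$ with the following property. If
$k=k(m)\le\log m$ tends to infinity, then for all sufficiently large $m$ every
circuit of depth $d$ for $\PMM_{m,k}$ has size at least $m^{k^\beta}$.
\end{theo}

\paragraph{Functions on product spaces.}
Let $E$ and $\Omega$ be finite nonempty sets. For $f:\Omega^E\to\mathbb R$, the
expectation $\E f$ and the norm $\|f\|=(\E f^2)^{1/2}$ refer to the uniform
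distribution. We use the orthogonal (Efron--Stein) decomposition
$f=\sum_{T\subseteq E}f^{=T}$, in which $f^{=T}$ depends only on the coordinates
in $T$ and $f^{=\emptyset}=\E f$; see~\cite[Chapter~8]{OD}. For $A\subseteq E$
let $\partial_Af:=\sum_{T\supseteq A}f^{=T}$. Then
\begin{equation}\label{eq:der}
\partial_Af(b)=\E_{b'}\sum_{Y\subseteq A}(-1)^{|Y|}f\big(b[Y\gets b']\big),
\end{equation}
where $b'$ is uniform, and $b[Y\gets b']$ agrees with $b'$ on $Y$ and with $b$
elsewhere.

\section{The Basic Linear Program in $\AC^0$}

\begin{theo}\label{thm:upper}
\begin{enumerate}
\item[(1)] If $c<1$ and $s<\vartheta_\Gamma(c)$, then $\Gap_\Gamma(c,s)$ is in
uniform $\AC^0$.
\item[(2)] For every $\varepsilon>0$, uniform $\AC^0$-circuits can compute from
$I$ an assignment of value at least $(\rho_\Gamma-\varepsilon)\val(I)$.
\end{enumerate}
\end{theo}

For distributions $x_1,\dots,x_r$ on $\Sigma$ let $\phi_P(x_1,\dots,x_r)$ be the
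maximum of $\E_\mu P$ over all $\mu$ with these marginals. For $x=(x_v)_v$ let
$\Phi(x)$ be the average of $\phi_P(x_{v_1},\dots,x_{v_r})$ over the constraints
of $I$. Then $\lp(I)=\max_x\Phi(x)$.

\begin{lem}\label{lem:lp}
For every $\varepsilon>0$ there is a finite set $D$ of distributions on $\Sigma$
such that uniform $\AC^0$-circuits can compute from $I$ a family $x$ with all
$x_v\in D$ and $\Phi(x)\ge\lp(I)-\varepsilon$.
\end{lem}

\begin{proof}
We use projected supergradient ascent with the standard analysis
(cf.~\cite{Zin}). By duality, $\phi_P(x_1,\dots,x_r)$ is the minimum of
$\sum_j\langle a_j,x_j\rangle$ over all $a_1,\dots,a_r\in\mathbb R^\Sigma$ that
satisfy $\sum_ja_j(z_j)\ge P(z)$ for every $z\in\Sigma^r$. This polyhedron does
not depend on the $x_j$. Choose one point in each of its minimal faces. The
minimum is always attained at one of these finitely many points. Let $L$ bound
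the Euclidean norms $|a_j|$ of their components, for all $P\in\Gamma$.

Let $1/\eta$ be a large integer and $T:=\eta^{-2}$. Let every $x^1_v$ be uniform.
Given $x^t$, take for each constraint $C$ the first chosen point $a^C$ that
attains the minimum at $x^t$. Let $g^t_v$ be the average of $a^C_j$ over the
pairs $(C,j)$ such that $v$ is the $j$th variable of $C$. Put $g^t_v:=0$ if there
is no such pair. Compute an estimate $\tilde g_v^t$ of this average with error at
most $\eta$. Let $x_v^{t+1}$ be the distribution nearest to
$x^t_v+\eta\tilde g^t_v$.

The estimates come from a fixed finite set. Hence all $x_v^t$ with $t\le T$ lie
in a finite set $D$ independent of $I$. Apart from the estimates, each step
consists of look-ups in fixed finite tables. So the iteration runs in uniform
$\AC^0$.

Let $y$ maximize $\Phi$. Projection onto a convex set does not increase
distances, so
\[
|x_v^{t+1}-y_v|^2\le|x_v^t-y_v|^2-2\eta\langle\tilde g_v^t,y_v-x_v^t\rangle+\eta^2(L+1)^2 .
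\]
Two distributions have distance at most $\sqrt2$. Summing over $t$ gives
\[
\frac1T\sum_{t=1}^T\langle g_v^t,y_v-x_v^t\rangle\le\eta\big(3+(L+1)^2\big).
\]
If $I$ has $M$ constraints, the choice of the $a^C$ yields
\[
\Phi(y)-\Phi(x^t)\le\sum_v\frac{\deg v}{M}\,\langle g_v^t,y_v-x_v^t\rangle ,
\]
and the weights sum to $r$. So for small $\eta$ some $t$ satisfies
$\Phi(x^t)\ge\lp(I)-\varepsilon/2$. We estimate each average $\Phi(x^t)$ within
$\varepsilon/4$ and output the $x^t$ with the largest estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
(1) Choose a rational $\delta>0$ with $s+\delta<\vartheta_\Gamma(c)$. Suppose
that $\val(I)\le s$. Form a disjoint union $I^+$ of copies of $I$ and of single
constraints, the latter making up a $\delta$ fraction of all constraints. Then
$\val(I^+)<\vartheta_\Gamma(c)$, and therefore
$(1-\delta)\lp(I)+\delta=\lp(I^+)<c$. So $\lp(I)<(c-\delta)/(1-\delta)$, and
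this constant is smaller than $c$ because $c<1$. If $\val(I)\ge c$, then
$\lp(I)\ge c$. Lemma~\ref{lem:lp} and an estimate of $\Phi(x)$ distinguish the
two cases.

(2) We use the variable folding of Raghavendra and Steurer~\cite{RS}. Take $x$
from Lemma~\ref{lem:lp}, assume $\varepsilon\le1$, and let
$K:=\lceil r^2/\varepsilon\rceil$. Define an instance $I^*$ with the variables
$D\times[K]$. For every constraint $(P,v_1,\dots,v_r)$ of $I$ and all distinct
$i_1,\dots,i_r\in[K]$, it has the constraint
$(P,(x_{v_1},i_1),\dots,(x_{v_r},i_r))$. Then $\lp(I^*)\ge\Phi(x)$. Hence some
$\alpha:D\times[K]\to\Sigma$ has value at least $\rho_\Gamma\Phi(x)$ on $I^*$.

Let $p$ be a prime with $N<p\le2N$, and let $h$ be a random polynomial of degree
less than $r$ over $\{0,\dots,p-1\}=\mathbb F_p$. Put
$i(v):=1+(h(v)\bmod K)$. For distinct $v_1,\dots,v_r$ the tuple
$(i(v_1),\dots,i(v_r))$ is within statistical distance $r^2/K+rK/N$ of a uniform
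tuple of distinct indices. So for large $N$ the assignment
$v\mapsto\alpha(x_v,i(v))$ has expected value at least
$\rho_\Gamma\val(I)-3\varepsilon$ on $I$. There are only $O(N^r)$ pairs
$(\alpha,h)$, and arithmetic on $O(\log N)$ bits is in uniform $\AC^0$. We
estimate the values of all these assignments within $\varepsilon$ and output the
best. The total additive loss is at most $5\varepsilon$. As
$\val(I)\ge|\Sigma|^{-r}$, rescaling $\varepsilon$ gives the claim.
\end{proof}

\section{Inapproximability of $\CSP(\Gamma)$ by $\AC^0$}

\begin{theo}\label{thm:main}
For every $d$ there is a $\gamma>0$ such that the following holds for all
$\Gamma$ and all $c,s$ with $\vartheta_\Gamma(c)<s<c\le1$. For all sufficiently
large $N$, every circuit of depth $d$ that solves $\Gap_\Gamma(c,s)$ on
instances of size $N$ has size at least
\[
N^{(\log N)^\gamma}.
\]
This remains true if each variable occurs at most a constant number of times,
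the constant depending on $\Gamma$, $c$ and $s$. In particular,
$\Gap_\Gamma(c,s)\notin\AC^0$.
\end{theo}

\subsection{From Fourier concentration to pseudorandomness}

Let $\mathcal S$ be a nonempty family of subsets of $E$ that is closed under
taking subsets. For $f:\Omega^E\to\mathbb R$ put
\[
\Pi_{\mathcal S}f:=\sum_{T\in\mathcal S}f^{=T},\qquad
\tail_{\mathcal S}(f):=\|f-\Pi_{\mathcal S}f\| .
\]
A distribution $\nu$ on $\Omega^E$ is \emph{$\mathcal S$-uniform} if its marginal
on $T\cup T'\cup\{a,a'\}$ is uniform for all $T,T'\in\mathcal S$ and
$a,a'\in E$. In the next lemma the tails are measured under the uniform
distribution only.

\begin{lem}\label{lem:transfer}
For every circuit $\F$ of depth $d$ and size $S$ there are $W\le S^d+1$ circuits
$\F_1,\dots,\F_W$ with the same inputs, of depth at most $d+1$ and size at most
$S+1$, that have the following property. Substitute for each input a Boolean
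function of one coordinate of $b\in\Omega^E$, and let $f,f_1,\dots,f_W$ be the
resulting functions of $b$. Then for every $\mathcal S$ and every
$\mathcal S$-uniform $\nu$,
\[
|\E_\nu f-\E f|\le W\sum_{u=1}^W\tail_{\mathcal S}(f_u).
\]
\end{lem}

\begin{proof}
Unfold $\F$ into a formula, and number its at most $S^d$ leaves $1,\dots,W-1$
from left to right. Evaluate the formula from left to right, leaving an
$\wedge$-gate at its first false input and an $\vee$-gate at its first true
input. If the result is $1$, finish in an extra state $W$.

A leaf $u$ is visited if and only if, at each gate above $u$, none of the inputs
to the left of the path to $u$ decides that gate. This is a conjunction of gates
and negated gates of $\F$. Let $\F_u$ compute it, and let $\F_W:=\F$.

The current leaf and its value determine the next state. So for $u<w$ there is a
Boolean function $t_{uw}$ of one coordinate of $b$ that indicates a step from $u$
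to $w$. With $\delta_1:=1$ and $\delta_w:=0$ for $w>1$, we have
\begin{equation}\label{eq:rec}
f_w=\delta_w+\sum_{u<w}f_u\,t_{uw}.
\end{equation}
Let $g_u$ indicate that the evaluation, when started at $u$, reaches $W$. Then
$g_W=1$, $g_1=f$, and $g_u=\sum_{w>u}t_{uw}g_w$ for $u<W$. Put
\[
p_w:=\Pi_{\mathcal S}f_w,\qquad R_w:=p_w-\delta_w-\sum_{u<w}p_u\,t_{uw}.
\]
Subtracting \eqref{eq:rec} shows that $\|R_w\|\le\sum_u\tail_{\mathcal S}(f_u)$.
The function $R_w^2$ is a sum of functions each of which depends only on a set
$T\cup T'\cup\{a,a'\}$ with $T,T'\in\mathcal S$. Hence $\E_\nu R_w^2=\E R_w^2$,
and so $\E_\nu|R_w|\le\|R_w\|$. At every point of $\Omega^E$,
\[
\sum_{w\le W}R_w\,g_w=\sum_{w\le W}p_wg_w-g_1-\sum_{u<W}p_ug_u=p_W-f .
\]
As the $g_w$ are Boolean, $|\E_\nu p_W-\E_\nu f|\le\sum_w\|R_w\|$. Finally,
$\E_\nu p_W=\E p_W=\E f$.
\end{proof}

If $\mathcal S$ consists of all sets up to a polylogarithmic size, the lemma and
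the tail bound of Linial, Mansour and Nisan~\cite{LMN} give back Braverman's
theorem. Following the Fourier support of a computation step by step is
reminiscent of Zhandry's compressed oracles~\cite{Zha}. We need a family
$\mathcal S$ that excludes certain very small sets, and the corresponding tail
bound will hold only on average over a random graph.

\subsection{Independence on forests fools $\AC^0$}

A distribution on the labellings of the edges of a graph by elements of $\Omega$
is \emph{forest-uniform} if its marginal on every acyclic set of edges is
uniform. A lift $B^\pi$ with a labelling $b\in\Omega^{E(B)\times[n]}$ is given to
a circuit by the bits
\[
X_{e,i,j,\omega}=1\quad\iff\quad\pi_e(i)=j\ \text{ and }\ b_{(e,i)}=\omega .
\]
We write $\F(\pi,b)$ for the output of the circuit $\F$, and $\F^\pi$ for the
function $b\mapsto\F(\pi,b)$.

\begin{theo}\label{thm:forest}
For every $d$ there is a $\gamma>0$ such that the following holds for all
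sufficiently large $n$. Let $B$ be a graph with at most $n$ vertices and girth at
least $2\sqrt{\log n}$. For each $n$-lift $B^\pi$ let $\nu_\pi$ be a
forest-uniform distribution on its labellings by a finite set $\Omega$. Then
every circuit $\F$ of depth $d$ and size at most $n^{(\log n)^\gamma}$ satisfies
\[
\E_\pi\big|\,\E_{\nu_\pi}\F^\pi-\E\,\F^\pi\big|\le n^{-(\log n)^\gamma}.
\]
\end{theo}

For the proof fix $B$ and $\Omega$ as in the theorem, and set
\[
m:=\lfloor\sqrt n\rfloor,\qquad k:=\lfloor(\log m)^{1/4}\rfloor,\qquad
\ell:=2k(k+1)+2 .
\]
For large $n$ we have $\ell<2\sqrt{\log n}$, so $\ell$ is less than the girth of
$B$. A set of $k$ edges on a path is \emph{spread} on that path if at least $k$
edges of the path lie between any two of them. If $Q$ is a path of $B$, then the
edges of $B^\pi$ above $Q$ form $n$ disjoint paths, the \emph{strands} above $Q$.

\begin{lem}\label{lem:spread}
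For every $d\ge1$ there is a $\gamma_0>0$ such that the following holds for all
sufficiently large $n$, with $\lambda:=(\log n)^{\gamma_0}$. Let $\F$ have depth
at most $d$ and size at most $n^\lambda$. Let $Q$ be a path of length $\ell$ in
$B$, and let $e_1,\dots,e_k$ be spread on $Q$, in this order. Choose $\pi$ and a
strand above $Q$ uniformly, and let $A$ consist of the edges of this strand above
$e_1,\dots,e_k$. Then
\[
\E_{\pi,A}\|\partial_A\F^\pi\|^2\le n^{-\lambda}.
\]
\end{lem}

\begin{proof}
Take $\beta\le1$ from Theorem~\ref{thm:bip} for depth $d+5$, and let
$\gamma_0:=\beta/5$. Then $\lambda=o(k^\beta)$, and in particular
$\lambda=o(k)$.

Choose independently and uniformly a lift $\pi$, two labellings $b,b'$, and edges
$a_j\in\{e_j\}\times[n]$ for $j\in[k]$. Say that \emph{the test succeeds} if the
Boolean function
\[
Y\mapsto\F\big(\pi,b[Y\gets b']\big),\qquad Y\subseteq\{a_1,\dots,a_k\},
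\]
depends on each of its $k$ arguments. Let $\theta$ be the probability of success.
Let $\theta_{=}$ be this probability conditioned on all $a_j$ lying on one
strand, and $\theta_{\ne}$ this probability conditioned on their lying on $k$
different strands. If the test fails, the alternating sum in \eqref{eq:der}
vanishes. So by Jensen's inequality
\begin{equation}\label{eq:test}
\E_{\pi,A}\|\partial_A\F^\pi\|^2\le4^k\theta_= .
\end{equation}

\medskip\noindent
\textit{Claim 1.} $\theta_{\ne}\le2n^{-k/(4d)}$.

\smallskip\noindent
The $a_j$ lie on different strands with probability at least $1-k^2/n\ge1/2$. So
it suffices to show that $\theta\le n^{-k/(4d)}$. We draw the $a_j$ from the
variables left free by a random restriction, a device used for planted cliques
by Rossman~\cite{Ros08} and by Chen and Flum~\cite{CF}.

Choose $\pi$ and two labellings $b^0,b^1$ uniformly. For
$y\in\{0,1\}^{E(B)\times[n]}$ let $b^y$ give each edge $a$ the label $b_a^{y_a}$.
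The function $H(y):=\F(\pi,b^y)$ has a circuit of depth at most $d$ with at most
$n^\lambda$ gates, because each input of $\F$ becomes a constant or a literal.
Choose an $n^{-1/2}$-random restriction $\xi$ of $y$. Choose $a_j$ uniformly
among the free positions in the block $\{e_j\}\times[n]$, or in the whole block
if it has no free position. Complete $\xi$ to a string $y$ by uniform bits, and
put $b:=b^y$ and $b':=b^{1-y}$. By symmetry, the $a_j$ are independent and
uniform in their blocks. Given $\xi$, $y$ and the $a_j$, the triple $(\pi,b,b')$
is uniform. So this experiment has the distribution that defines $\theta$.

Apply Theorem~\ref{thm:switch} with $p=n^{-1/(2d)}$. Except with probability
$n^\lambda(10pk)^k\le n^{\lambda-k/(3d)}$, the restricted function $H|_\xi$ has a
decision tree of depth at most $k$, and hence depends on fewer than $2^k$
variables. By the Chernoff bound, each of the $k$ blocks has at least $\sqrt n/2$
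free positions, except with probability $k\exp(-\sqrt n/8)$. If neither exception
occurs, the test can succeed only if $H|_\xi$ depends on every $y_{a_j}$.
Therefore
\[
\theta\le n^{\lambda-k/(3d)}+k\exp(-\sqrt n/8)+\big(2^{k+1}/\sqrt n\big)^k\le n^{-k/(4d)} .
\]

\medskip\noindent
\textit{Claim 2.} $\theta_=\le n^{-2\lambda}$.

\smallskip\noindent
Suppose not. We construct a circuit for $\PMM_{m,k}$. Choose disjoint sets
$Z_1,\dots,Z_{k-1}\subseteq[n]\setminus\{1\}$ of size $m-1$. Identify each set
$\{1\}\cup Z_j$ with $[m]$ so that $1$ corresponds to $1$.

Given $\sigma_1,\dots,\sigma_k$, define perfect matchings above the edges of $Q$
as follows. For each $j<k$, the $k$ edges that follow $e_j$ on $Q$ receive
$\sigma_1,\dots,\sigma_k$, read in the direction of $Q$. Here these permutations
act on $\{1\}\cup Z_j$ and fix all other points. All remaining edges of $Q$,
including $e_1,\dots,e_k$, receive the identity. Let $a_j$ be the edge above
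$e_j$ at the point $1$.

If $\sigma_k\circ\dots\circ\sigma_1$ fixes $1$, then all $a_j$ lie on one strand.
Otherwise, for $j<k$ the strand of $a_j$ is at a point of $Z_j$ when it reaches
$e_{j+1}$, and it stays at that point. In this case the $a_j$ lie on $k$
different strands.

Now rename the points above each of the $\ell+1$ vertices of $Q$ by independent
uniform permutations. Consider the configurations that consist of matchings
above $Q$ and marked edges $a_1,\dots,a_k$. The group $\Sym(n)^{\ell+1}$ acts
transitively on those with all marked edges on one strand, and also on those
with the marked edges on $k$ different strands. Indeed, every bijection between
the strands of two configurations is induced by a renaming. So the renamed
configuration is uniform of its kind. Choose $\pi_e$ for the edges $e$ outside
$Q$ and the labellings $b,b'$ uniformly, and run the test. It succeeds with
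probability $\theta_=$ on every positive instance and with probability
$\theta_{\ne}$ on every negative instance.

Once the random choices are fixed, the names of the $a_j$ are fixed. In each of
the $2^k$ evaluations of $\F$, every input is then a constant or an entry of one
of the given permutation matrices. So the test is computed by a circuit of depth
$d+3$ and size at most $n^{\lambda+2}$.

We remove the randomness in the manner of Ajtai and Ben-Or~\cite{AB}. A
disjunction of $\lceil n^{2\lambda+2}\rceil$ independent tests rejects a positive
instance with probability at most $\exp(-n^2)$. By Claim~1 and $\lambda=o(k)$, it
accepts a negative instance with probability at most $1/2$. A conjunction of
$n^2$ independent such disjunctions errs on each instance with probability at
most $2^{-n^2}$. There are at most $2^{km^2}<2^{n^2}$ instances, so some choice
of the randomness is correct on all of them. We obtain a circuit for
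$\PMM_{m,k}$ of depth $d+5$ and size at most $n^{3\lambda+7}\le m^{7\lambda}$. As
$\lambda=o(k^\beta)$, this contradicts Theorem~\ref{thm:bip}.

\medskip
The lemma follows from \eqref{eq:test} and Claim~2, since $4^k\le n^\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Call a set of $k$ edges of $B^\pi$ \emph{forbidden} if it is spread on some path
of length $\ell$ in $B^\pi$. Let $\mathcal S_\pi$ consist of the sets of edges
that have no forbidden subset.

We check that $\nu_\pi$ is $\mathcal S_\pi$-uniform. Suppose that
$T\cup T'\cup\{a,a'\}$ contains a cycle. The cycle is longer than $\ell$, so it
contains a path of length $\ell$. One of $T,T'$ contains at least
$(\ell-2)/2=k(k+1)$ edges of this path. Taking every $(k+1)$st of these gives a
forbidden set. Hence for $T,T'\in\mathcal S_\pi$ the union is acyclic, and
$\nu_\pi$ is uniform on it.

Let $\gamma_0$ and $\lambda$ be given by Lemma~\ref{lem:spread} for depth $d+1$,
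and put $\gamma:=\gamma_0/2$. Then $\F$ has size $S\le n^{\sqrt\lambda}$. Let
$\F_1,\dots,\F_W$ be the circuits of Lemma~\ref{lem:transfer}. They do not depend
on $\pi$, and Lemma~\ref{lem:spread} applies to each of them. By orthogonality,
\[
\tail_{\mathcal S_\pi}(\F_u^\pi)^2\le\sum_{A\text{ forbidden}}\|\partial_A\F_u^\pi\|^2 .
\]
A path of length $\ell$ in $B^\pi$ projects to a non-backtracking walk in $B$.
By the girth bound this walk is a path $Q$, and the given path is a strand above
$Q$. Again by the girth bound, $Q$ is determined by its two ends and its middle
vertex. So there are at most $n^3$ choices of $Q$. Each has at most
$2^\ell\le n$ spread subsets and exactly $n$ strands. Lemma~\ref{lem:spread}
gives
\[
\E_\pi\tail_{\mathcal S_\pi}(\F_u^\pi)^2\le n^{5-\lambda}.
\]
For fixed $\pi$, each input of $\F$ depends on a single label. So
Lemma~\ref{lem:transfer} and the Cauchy--Schwarz inequality yield
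\[
\E_\pi\big|\,\E_{\nu_\pi}\F^\pi-\E\,\F^\pi\big|\le W^2n^{(5-\lambda)/2}
\le4n^{2d\sqrt\lambda+(5-\lambda)/2}\le n^{-\sqrt\lambda}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix an instance $I$ with $\lp(I)\ge c$ and $\val(I)<s$, and put
$\varepsilon:=(s-\val(I))/5$. Call an instance with $M$ constraints \emph{dense}
if it has at most $\varepsilon^2M/(16r\ln|\Sigma|)$ variables. Lifts of dense
instances are dense.

\begin{lem}\label{lem:sound}
Let $J$ be dense with $M$ constraints. A random $t$-lift of $J$ has value at most
$\val(J)+\varepsilon$, except with probability at most
$\exp(-\varepsilon^2Mt/(16r))$.
\end{lem}

\begin{proof}
Fix an assignment $\alpha$ to the variables of the lift, and let $Z$ be the
number of constraints it satisfies. Assign to each variable $v$ of $J$ the value
$\alpha(v,i_v)$, with independent uniform $i_v\in[t]$. This satisfies a
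constraint $C$ with the same probability with which $\alpha$ satisfies $(C,i)$ in
the random lift. Hence $\E Z\le\val(J)Mt$.

Exchanging two values of one permutation changes $Z$ by at most $2$. So exposing
the $rMt$ values of the permutations one by one gives a martingale with
differences at most $2$. By Azuma's inequality, $Z>\E Z+\varepsilon Mt$ has
probability at most $\exp(-\varepsilon^2Mt/(8r))$. As $J$ is dense, there are at
most $\exp(\varepsilon^2Mt/(16r))$ assignments $\alpha$.
\end{proof}

Let $N$ be large, $n:=\lfloor\sqrt N\rfloor$ and
$g:=\lceil2\sqrt{\log n}\,\rceil$.

\paragraph{An instance of large girth.}
Repeat every constraint of $I$ the same constant number of times, so that the
resulting instance $I'$ has at least twice as many constraints as density
requires. Suppose that $G(I')$ has $v_0$ vertices and maximum degree $\Delta$.
Take a random $t$-lift of $I'$ with
$t:=\lceil4gv_0\Delta^g/\varepsilon\rceil$.

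A cycle of length $j<g$ in its incidence graph is determined by a starting
vertex and a non-backtracking walk of length $j$ in $G(I')$. There are at most
$v_0t\Delta^j$ such pairs. Expose the lifted walk step by step. If its first
$j-1$ steps form a path, then the last edge has not been exposed, and it returns
to the start with probability at most $1/(t-g)\le2/t$. So the expected number of
cycles shorter than $g$ is at most $2gv_0\Delta^g\le\varepsilon t/2$. By Markov's
inequality and Lemma~\ref{lem:sound}, some $t$-lift has at most $\varepsilon t$
such cycles and value at most $\val(I)+\varepsilon$.

Delete one constraint from each of these cycles. Then delete further constraints
until exactly $\lfloor\varepsilon t\rfloor$ are missing above each constraint of
$I'$. The resulting instance $J$ has the following properties.
\begin{enumerate}
\item[(a)] $J$ is dense, and $\val(J)\le\val(I)+3\varepsilon$.
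\item[(b)] $B:=G(J)$ has girth at least $g$, degree at most $\Delta$, and
$n^{o(1)}$ vertices.
\item[(c)] Equally many constraints of $J$ lie above each constraint of $I$.
\end{enumerate}

\paragraph{The two distributions.}
The basic linear program of $I$ has a rational optimal solution $(x_v),(\mu_C)$.
Let $q$ be a common denominator. For each variable $v$ choose
$\alpha_v:[q]\to\Sigma$ that maps the uniform distribution to $x_v$. For each
constraint $C=(P,v_1,\dots,v_r)$ list $q$ tuples with frequencies $\mu_C$. The
$j$th entries of these tuples are a rearrangement of
$\alpha_{v_j}(1),\dots,\alpha_{v_j}(q)$. So there are $\tau_{C,v_j}\in\Sym(q)$
such that for uniform $z\in[q]$,
\begin{equation}\label{eq:mu}
\big(\alpha_{v_1}(\tau_{C,v_1}(z)),\dots,\alpha_{v_r}(\tau_{C,v_r}(z))\big)
\ \text{ has distribution }\mu_C .
\end{equation}

Let $\Omega:=\Sym(q)$. An $n$-lift $B^\pi=G(J^\pi)$ and a labelling $b$ of its
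edges by $\Omega$ define a $q$-lift $(J^\pi)^b$ of $J^\pi$. This instance has
degree at most $\Delta$, and by (b) at most $N$ variables and constraints. If
$\pi$ and $b$ are uniform, then (a) and two applications of
Lemma~\ref{lem:sound} give
\begin{equation}\label{eq:no}
\Pr\big[\val\big((J^\pi)^b\big)\le s\big]=1-o(1).
\end{equation}

For a vertex $u$ of $B^\pi$ let $\bar u$ be the vertex of $G(I)$ below it. To
sample from the second distribution $\nu_\pi$, choose independent uniform
$h_u\in\Sym(q)$ for all vertices $u$. Give each edge $(C,v)$ of $B^\pi$ the label
\[
b_{C,v}:=h_v\circ\tau_{\bar C,\bar v}\circ h_C^{-1}.
\]
This distribution is forest-uniform. Indeed, a nonempty acyclic set of edges has
a leaf $u$. The permutation $h_u$ makes the label of the edge at $u$ uniform and
independent of the other labels in the set, and we can continue by induction.

Consider the assignment $(v,z)\mapsto\alpha_{\bar v}(h_v^{-1}(z))$ for
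$(J^\pi)^b$. By \eqref{eq:mu}, the tuples that it gives to the $q$ constraints
above a constraint $C$ of $J^\pi$ have frequencies $\mu_{\bar C}$. By (c) its
value is $\lp(I)$. Hence
\begin{equation}\label{eq:yes}
\val\big((J^\pi)^b\big)\ge c\quad\text{for all $\pi$ and all $b$ in the support of $\nu_\pi$}.
\end{equation}

\paragraph{The lower bound.}
Let $\gamma_1$ be the constant of Theorem~\ref{thm:forest} for depth $d+1$, and
let $\gamma:=\gamma_1/2$. Suppose that a circuit of depth $d$ and size less than
$N^{(\log N)^\gamma}$ solves $\Gap_\Gamma(c,s)$ on instances of size $N$ and
degree at most $\Delta$.

Fix a numbering of the variables and constraints of $(J^\pi)^b$; their names do
not depend on $\pi$ or $b$. Let $C=(P,v_1,\dots,v_r)$ be a constraint of $J$, and
let $e=(C,v_j)$. The $j$th variable of the constraint $(C,i,z)$ is
$(v_j,\pi_e(i),b_{(e,i)}(z))$. So each bit of the table of $(J^\pi)^b$ is a
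constant or a disjunction of input bits of Theorem~\ref{thm:forest}. Substituting
these, we get a circuit $\F$ of depth $d+1$ and size at most
$n^{(\log n)^{\gamma_1}}$. By \eqref{eq:yes} we have $\E_{\nu_\pi}\F^\pi=1$ for
all $\pi$. By \eqref{eq:no} we have $\E_\pi\E\,\F^\pi=o(1)$. This contradicts
Theorem~\ref{thm:forest}. \qed

\begin{cor}\label{cor:ratio}
Let $\rho_\Gamma<\rho\le1$. No $\AC^0$-circuits compute, for all instances $I$, a
number between $\rho\val(I)$ and $\val(I)$, or an assignment of value at least
$\rho\val(I)$. For $\rho<\rho_\Gamma$ both tasks can be solved in uniform $\AC^0$.
\end{cor}

\begin{proof}
Let $\rho>\rho_\Gamma$. Choose $I_0$ and $s$ with $\val(I_0)<s<\rho c$, where
$c:=\lp(I_0)$. A solution of the first task decides $\Gap_\Gamma(c,s)$. So does a
solution of the second, since we can estimate the value of an assignment. This
contradicts Theorem~\ref{thm:main}. The last statement follows from
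Theorem~\ref{thm:upper}(2) and an estimate from below of the value of the
assignment found there.
\end{proof}

\section{The Complexity of Approximating \Cut}

For the best-known problems the required integrality gaps are immediate.

\begin{cor}\label{cor:examples}
For every $\varepsilon>0$, $\AC^0$-circuits cannot distinguish the following,
even on instances of bounded degree:
\begin{enumerate}
\item[(1)] bipartite graphs from graphs in which every cut contains at most a
$1/2+\varepsilon$ fraction of the edges;
\item[(2)] satisfiable systems of equations $u-v=a$ over $\mathbb Z_q$ from
systems of value at most $1/q+\varepsilon$, for any fixed $q\ge2$;
\item[(3)] satisfiable sets of clauses with exactly two literals from sets of
value at most $3/4+\varepsilon$.
\end{enumerate}
In each case a random assignment shows that the constant is optimal.
\end{cor}

\begin{proof}
Each of these predicates is satisfied with probability $1$ under some
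distribution with uniform marginals. So all instances have $\lp(I)=1$. Apply
Theorem~\ref{thm:main}, taking for $I$ a large complete graph in (1), all $q$
equations on one pair of variables in (2), and all four clauses on one pair of
variables in (3).
\end{proof}

The systems in (2) are unique games. The next proposition, which uses a standard
ball-growing argument, shows that the constant $\gamma$ in
Theorem~\ref{thm:main} must tend to $0$ as the depth grows.

\begin{prop}\label{prop:cut}
Let $s<1$ and $\delta>0$. For \Cut, the problem $\Gap(1,s)$ has circuits of
constant depth and size $N^{O((\log N)^\delta)}$. It also has circuits of
polynomial size and depth $O(\log\log N)$.
\end{prop}

\begin{proof}
Let $\varepsilon:=1-s$ and $L:=\lceil\log_{1+\varepsilon}N\rceil+1$. Suppose that
the graph has no closed walk of length $2L+1$. Then it has no shorter closed walk
of odd length either, so all balls of radius at most $L$ are bipartite. Take a
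vertex that is not isolated, and let $m_j$ be the number of edges inside the ball
of radius $j$ around it. Since $1\le m_1$ and $m_{L+1}\le N$, some $j\in[L]$
satisfies $m_{j+1}<(1+\varepsilon)m_j$. Fewer than $\varepsilon m_j$ edges leave
this ball. Colour it properly with two colours, remove it, and repeat. The
resulting cut has value more than $1/(1+\varepsilon)>s$.

Under the promise, the graph is therefore bipartite if and only if the $(2L+1)$st
Boolean power of its adjacency matrix has a zero diagonal. A Boolean product of
$t$ matrices can be computed in depth $2$ and size $N^{O(t)}$. Use a balanced
tree of such products, with $t=\lceil(2L+1)^\delta\rceil$ for the first statement
and $t=2$ for the second.
\end{proof}

This argument needs the positive instances to be exactly bipartite. For \Cut\ and
small $\varepsilon>0$, we do not know whether
$\Gap(1-\varepsilon,1/2+\varepsilon)$ has constant-depth circuits of
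quasipolynomial size. Theorem~\ref{thm:main} excludes polynomial size.

\end{document}
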